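\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\epsilon}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\geo}{\partial_\infty}
\newcommand{\Fmod}{F_{mod}}
\newcommand{\simod}{\sigma_{mod}}
\newcommand{\taumod}{\tau_{mod}}
\newcommand{\diamot}{\diamondsuit_{\tau_{mod}}}
\DeclareMathOperator{\st}{st}
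\DeclareMathOperator{\ost}{ost}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{A Morse Lemma for quasiflats of every dimension\\
in symmetric spaces and euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We extend the Morse Lemma of Kapovich, Leeb and Porti from quasigeodesics to
quasiflats of every dimension $k$ up to the rank. If the long chords of a
$k$-quasiflat in a symmetric space or euclidean building stay away from the
codimension $k$ faces of the Weyl chamber, then the quasiflat lies uniformly
close to boundedly many maximal flats. If they stay away from one such face,
it lies close to boundedly many parallel sets. Quasidisks lie close to the
diamonds spanned by their boundary points. The case $k=1$ is the Morse Lemma,
and the case when $k$ equals the rank is the quasiflat theorem of Kleiner--Leeb
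and Eskin--Farb. For symmetric spaces we find the optimal shape of the parallel
sets and show that codimension $k$ cannot be replaced by codimension $k+1$.
\end{abstract}

\tableofcontents

\section{Introduction}

Quasigeodesics in a symmetric space of rank one, or in a tree, stay close to
geodesics. This {\em Morse Lemma} has two known extensions to higher rank.
Following \cite{KLP}, let us call symmetric spaces of noncompact type and
(possibly nondiscrete) euclidean buildings without flat factor {\em model
spaces}. Kleiner and Leeb \cite{KL}, and Eskin and Farb \cite{EF} for symmetric
spaces, showed that a quasiflat of dimension $\rank X$ in a model space $X$ lies
near finitely many maximal flats. Kapovich, Leeb and Porti
\cite[Theorem 1.3]{KLP} showed that a uniformly regular quasigeodesic lies near
a diamond, a Weyl cone or a parallel set. The two theorems concern the largest
and the smallest dimension. The first needs no regularity assumption, while
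the second is false without one.

The purpose of this paper is to prove a Morse Lemma in all dimensions
$1\le k\le\rank X$, of which these theorems are the extreme cases. The
appropriate regularity condition in dimension $k$ is the one satisfied by a
generic $k$-plane in a maximal flat: its directions miss the faces of
{\em codimension $k$} of the model chamber $\simod$. We begin with the simplest
form of the result. By a {\em chord} of a map $q$ into $X$ we mean a segment
$q(x)q(y)$.

\begin{thm}[Morse Lemma for quasiflats, regular case]\label{thm:reg}
Let $1\le k\le\rank X$, let $\Om\subset\R^k$ be closed, and let $q:\Om\to X$ be a
quasiisometric embedding. Suppose that all chords of length $\ge B$ have their
types in a compact set $\Theta\subset\simod$ which is disjoint from the faces of
codimension $k$.

(i) If $\Om$ is compact, then every point of $q(\Om)$ is within distance $D$ of
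$q(\partial\Om)$ or of a diamond $\diamondsuit_{\simod}(q(y_-),q(y_+))$ with
$y_\pm\in\partial\Om$.

(ii) If $\Om=\R^k$, then $q(\Om)$ lies in the $D$-neighborhood of finitely many
maximal flats.

Both $D$ and the number of flats are bounded in terms of $X$, $\Theta$, $B$ and
the quasiisometry constants.
\end{thm}

For $k=1$ the hypothesis is coarse uniform regularity. It becomes weaker as $k$
grows, and it is empty for $k=\rank X$.

\medskip
{\bf Regularity relative to $k$ face types.}
Let $\De$ be the euclidean Weyl chamber and $d_\De$ the $\De$-valued distance.
We normalize the simple roots to have norm one. Fix a tuple
$\T=(\taumod^1,\dots,\taumod^k)$ of nonempty faces of $\simod$, where
$1\le k\le\rank X$, and let $\taumod$ be the face which they span. For
$p,w\in X$ put
$$a_i(p,w)=\min\{\alpha(d_\De(p,w)):
\alpha\hbox{ is a simple root not vanishing identically on }\taumod^i\}.$$
Thus the segment $pw$ is $\taumod^i$-regular if and only if $a_i(p,w)>0$.

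\begin{dfn}[Regular map]\label{dfn:reg}
Let $L\ge1$ and $A\ge0$. A map $q$ from a metric space into $X$ is
{\em $(\T,L,A)$-regular} if for all points $x,y$
$$d(q(x),q(y))\le L\,d(x,y)+A\quad\hbox{ and }\quad
\max_i a_i(q(x),q(y))\ge L^{-1}d(x,y)-A .$$
It is {\em $\T$-regular} if this holds for some $L$ and $A$.
\end{dfn}

In words, $q$ is a quasiisometric embedding, and each long chord is uniformly
$\taumod^i$-regular for {\em at least one} $i$, which may depend on the chord.
The conclusion of our main theorem nevertheless involves all $k$ face types at
once. We regard Weyl cones and parallel sets as diamonds with one or two tips
at infinity (section~\ref{sec:tips}), and we write $\taumod^+=\taumod$ and
$\taumod^-=\iota\taumod$, where $\iota$ is the opposition involution.

\begin{thm}[Morse Lemma for quasiflats]\label{thm:main}
Let $\Om\subset\R^k$ be closed and let $q:\Om\to X$ be $(\T,L,A)$-regular. There
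is a constant $C(L,X)$ such that the following holds with
$$D=C(L,X)\cdot(A+1)\quad\hbox{ and }\quad N=2k\,(10L)^{2k-2}.$$

(i) If $\Om$ is compact, then every point of $q(\Om)$ is within distance $D$ of
$q(\partial\Om)$ or of a diamond $\diamot(q(y_-),q(y_+))$ with
$y_\pm\in\partial\Om$.

(ii) If $\Om=\R^k$, then $q(\Om)$ lies in the $D$-neighborhood of at most $N^2$
parallel sets of type $\taumod$.

(iii) In general, there are sets $\La_\pm$ of at most $N$ simplices of type
$\taumod^\pm$ in $\geo X$, empty if $\Om$ is compact, such that every point of
$q(\Om)$ is within distance $D$ of $q(\partial\Om)$ or of a diamond
$\diamot(\eta_-,\eta_+)$ with $\eta_\pm\in q(\partial\Om)\cup\La_\pm$.
\end{thm}

The exponent $2k-2$ in (iii) is optimal (Example~\ref{ex:number}). The proof
uses neither of the two theorems recalled above. For $k=1$ it gives the Morse
Lemma of \cite{KLP}, see Remark~\ref{rem:kone}.

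As an illustration, let $X=SL(n,\R)/SO(n)$ and $q(x)=g(x)SO(n)$, and let
$s_1\ge\dots\ge s_n$ denote singular values. Part (ii) applies to every
$k$-quasiflat for which $\log(s_j/s_{j+k})(g(x)^{-1}g(y))$ grows linearly in
$|x-y|$, for some fixed $j$. The parallel sets then correspond to splittings of
$\R^n$ into $k+1$ subspaces of dimensions $j,1,\dots,1,n-j-k+1$.

\medskip
{\bf The optimal form.}
The types excluded in \cite{KLP} form an arbitrary nonempty union of codimension
one faces. Let, analogously, $\cS\subset\De$ be a nonempty union of faces of
codimension $k$. Each of these faces is cut out by a set $J$ of $k$ simple
roots. Let $\T_J$ be the tuple of the corresponding vertices of $\simod$, so
that the $a_i$ are given by the roots in $J$. We say that a map {\em avoids
$\cS$} if it is $\T_J$-regular for each such $J$. This means that it is a
quasiisometric embedding whose long chords have $\De$-lengths making a definite
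angle with $\cS$. A flat avoids $\cS$ precisely when none of its nondegenerate
segments has $\De$-length in $\cS$.

\begin{thm}[Optimal parallel sets]\label{thm:opt}
Let $X$ be a symmetric space and let $\cS$ be a nonempty union of codimension
$k$ faces of $\De$.

(i) Every $k$-quasiflat which avoids $\cS$, with constants $L$ and $A$, lies in
the $C\cdot(A+1)$-neighborhood of the parallel sets of at most $C$ flats of
dimension $k$ which avoid $\cS$. Here $C=C(L,X)$.

(ii) The parallel set $P$ of any $k$-flat avoiding $\cS$ contains a $k$-quasiflat
avoiding $\cS$ whose limit set has nonempty interior in $\geo P$.

(iii) For $m>k$, no $m$-quasiflat avoids $\cS$. For $1\le m<k$, there is an
$m$-quasiflat avoiding $\cS$ which does not lie in a bounded neighborhood of
finitely many parallel sets of lines.
\end{thm}

By (ii), the parallel sets in (i) cannot be replaced by totally geodesic
subspaces of smaller dimension. In particular, the $k$-quasiflats avoiding
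$\cS$ all lie near finitely many {\em maximal flats} if and only if no wall
contains a $k$-plane avoiding $\cS$. We do not know whether (i) holds in all
euclidean buildings. The constants $C(L,X)$ in both theorems come from
compactness arguments and are not explicit.

The domain of a regular quasiisometric embedding is hyperbolic by
\cite[Theorem 1.4]{KLP}. The counterpart for $k$ face types is:

\begin{cor}[Rank of the domain]\label{cor:rank}
A metric space which admits a $\T$-regular map into $X$ has asymptotic rank at
most $k$.
\end{cor}

{\bf Strategy of the proof.}
Near any point far from $\partial\Om$, differentiation yields a ball
$B(x,\rho)$ on which $q$ is almost an affine map into a maximal flat. This
affine map is again regular. The open stars of the simplices of types
$\taumod^i$ therefore induce a cover of $S^{k-1}$ by convex sets, of multiplicity
at most $k$. Its nerve carries a nonzero top-dimensional cycle. The support of
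the cycle singles out certain {\em essential} simplices of type $\taumod$, and
their antipodes are essential for $\iota\T$.

We then look at the set of points $y$ for which the $k$ numbers
$a_i(q(x),q(y))$ are almost equal. There all of them are large, because their
maximum is. A degree argument shows that each essential simplex is the starting
point of a branch of this set which runs to $\partial\Om$ or to infinity. Along
a branch, the $\taumod$-direction of the chord $q(x)q(y)$ hardly moves. Two
antipodal essential simplices thus produce two tips which are seen in almost
opposite directions, and their diamond passes nearby. A packing argument bounds
the number of tips at infinity.

\medskip
{\bf Organization of the paper.}
Section~\ref{sec:prelim} lists the facts which we quote.
Section~\ref{sec:geom} contains the estimates for $\taumod$-directions in model
spaces. In section~\ref{sec:maps} we construct the essential simplices, the sets
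$\La_\pm$ and the almost flat balls. Theorems~\ref{thm:reg}, \ref{thm:main}
and~\ref{thm:opt}(i) are proved in section~\ref{sec:morse}. The rank bound and
the examples are given in section~\ref{sec:sharp}.

\begin{rem}[Earlier work]
1) The idea of producing limit chambers from paths which avoid the walls,
bounding their number by euclidean growth, and joining them in pairs is due to
Eskin and Farb \cite{EF}. Wortman \cite{Wo} extended it to buildings. There the
paths come from a homological vanishing statement in degrees $\ge\rank X-1$,
which requires $k\ge\rank X$. Our replacement for it consists of
Lemma~\ref{lem:ess} and Proposition~\ref{prop:cont}.

2) The passage to an almost flat ball is an instance of coarse differentiation,
compare \cite{EFW}. It plays the role of the almost minimizing subpaths in
\cite{KLP}. The exponential stability of flags in Lemma~\ref{lem:contr} is well
known in various forms. It is used, for instance, in the proof of the case
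$k=1$ for symmetric spaces by Bochi, Potrie and Sambarino \cite{BPS}. The degree
argument is the continuation principle of Leray and Schauder \cite{LeS}.

3) There are higher dimensional Morse Lemmas in more general spaces, for
quasiflats of top rank \cite{LS,KLa} and for Morse quasiflats \cite{HKS}. They do
not cover our setting. A flat of dimension less than $\rank X$ bounds a flat
half-space, so it is not Morse in the sense of \cite{HKS}.
\end{rem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Model spaces}

We use the terminology of \cite[\S\S2--3]{KLP}. Euclidean buildings are meant in
the sense of \cite{KL}; in particular they are complete. The model flat $\Fmod$
is a euclidean vector space on which the Weyl group $W$ acts, and $v^+\in\De$
denotes the $W$-translate of $v\in\Fmod$. The function $d_\De$ is 1-Lipschitz in
each variable, and $d_\De(w,p)=\iota d_\De(p,w)$. A {\em parametrized flat} is a
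map $\phi:\Fmod\to X$ with $d_\De(\phi(v),\phi(v'))=(v'-v)^+$. For a chamber
$\sigma\subset\geo X$ and $v\in\De$, we write $[p,\sigma,v]$ for the point of the
euclidean Weyl chamber $V(p,\sigma)$ at $\De$-distance $v$ from $p$. Since
asymptotic rays do not diverge,
\begin{equation}\label{eq:asy}
d([p,\sigma,v],[p',\sigma,v])\le d(p,p').
\end{equation}
If $X$ is a symmetric space, $G$ denotes the identity component of its isometry
group. It acts transitively on parametrized flats.

The star $\st(\tau)$ of a simplex $\tau$ is the union of the chambers containing
it, and the open star $\ost(\tau)$ is the union of the open faces whose closures
contain it. For $\tau\subset\geo\Fmod$, the cone
$$C(\tau)=V(0,\ost(\tau))-\{0\}\subset\Fmod$$
is open and convex \cite[\S3.3]{KLP}.

We regard the $a_i$ also as $W$-invariant functions on $\Fmod$, and we put
$$a=\min_ia_i,\qquad b=\max_ia_i .$$
All these functions are 1-Lipschitz and positively homogeneous. The set
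$\{a_i>0\}$ is the disjoint union of the cones $C(\xi)$ over the simplices $\xi$
of type $\taumod^i$. Likewise, $\{a>0\}$ is the disjoint union of the $C(\tau)$
with $\tau$ of type $\taumod$. The latter cones are exactly the nonempty
intersections $C(\xi_1)\cap\dots\cap C(\xi_k)$ with $\xi_i$ of type $\taumod^i$,
the $\xi_i$ being faces of $\tau$.

Let $\varpi\in\De$ be the vector on which a simple root equals $0$ if it vanishes
identically on $\taumod$, and equals $1$ otherwise. It points to the interior of
$\taumod$, it has length $\ge1$, and
\begin{equation}\label{eq:dom}
v-t\varpi\in\De\quad\hbox{ for $v\in\De$ and $t\le a(v)$.}
\end{equation}
For $\tau\subset\geo\Fmod$ of type $\taumod$, let $\varpi_\tau$ be the
$W$-translate of $\varpi$ pointing to $\tau$. This vector depends only on $\tau$,
and $\varpi_{-\tau}=-\varpi_\tau$.

Objects attached to the tuple $\iota\T$ carry a minus sign, and those attached
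to $\T$ may carry a plus sign. We have $a_i^-(v)=a_i(-v)$. Hence a
$(\T,L,A)$-regular map is also $(\iota\T,L,A)$-regular.

\begin{fact}\label{fact:buil}
(i) In a euclidean building, let $w=[p,\sigma,v]$. The {\em Weyl hull}
$\{[p,\sigma,v']:v'\in\De,\ v-v'\in\De\}$ depends only on $p$ and $w$. In
particular, it lies in every apartment through these points \cite[\S3.5]{KLP}.

(ii) Every flat in a euclidean building lies in an apartment \cite[\S4.6]{KL}.
Every point of a spherical building has an antipode in every apartment
\cite[\S3.6]{KL}.

(iii) Asymptotic cones of $X$ are euclidean buildings of the same type, and
ultralimits of maximal flats are apartments \cite[ch.~5]{KL}.
\end{fact}

\subsection{Diamonds with ideal tips}\label{sec:tips}

A {\em tip} $\eta_\pm$ is either a point of $X$ or a simplex of type
$\taumod^\pm$ in $\geo X$. We define $\diamot(\eta_-,\eta_+)$ to be
\begin{itemize}
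\item the diamond of \cite{KLP}, if both tips are points and $\eta_-\eta_+$ is
$\taumod$-regular;
\item the Weyl cone $V(\eta_\mp,\st(\eta_\pm))$, if $\eta_\mp$ is a point and
$\eta_\pm$ is a simplex;
\item the parallel set $P(\eta_-,\eta_+)$, if the tips are opposite simplices;
\end{itemize}
and to be empty otherwise. The next fact follows from the nestedness of Weyl
cones and the description of diamonds as intersections of opposite Weyl cones
\cite[\S\S3.2--3.5]{KLP}.

\begin{fact}\label{fact:diamo}
Let $z\in P(\tau_-,\tau_+)$, where $\tau_\pm$ are opposite simplices of types
$\taumod^\pm$. Suppose that, for each sign, $\eta_\pm=\tau_\pm$ or
$\eta_\pm\in V(z,\ost(\tau_\pm))-\{z\}$. Then $z\in\diamot(\eta_-,\eta_+)$.
\end{fact}

\subsection{Topological tools}

\begin{fact}\label{fact:top}
(i) (Nerve theorem, \cite[\S4.G]{Ha}.) Let a manifold be covered by finitely many
open sets whose nonempty intersections are contractible. Then the map to the
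nerve defined by a partition of unity, with each function vanishing outside the
corresponding set, is a homotopy equivalence.

(ii) (\cite[ch.~I]{Wh}.) If no connected subset of a compact metric space meets
both of the closed sets $K_1$ and $K_2$, then some open and closed subset
contains $K_1$ and misses $K_2$.

(iii) (Homotopy invariance of the degree, \cite{LeS}.) Let
$O\subset S^{k-1}\times[\rho,\infty)$ be bounded and relatively open, with slices
$O_s\subset S^{k-1}$. If $h:\bar O\to\R^{k-1}$ is continuous and has no zero in
$\bar O-O$, then the Brouwer degree $\deg(h(\cdot,s),O_s,0)$ is independent of
$s$, and hence zero.
\end{fact}

\section{Geometry of regular segments}\label{sec:geom}

\subsection{Markers and their contraction property}

We record the $\taumod$-direction of a segment by a point of $X$. This allows us
to treat symmetric spaces and buildings together.

\begin{dfn}[Marker]
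For $p,w\in X$ and $0\le t<a(p,w)$, the {\em marker} at depth $t$ is
$$\mu_t(p,w)=[p,\sigma,t\varpi],$$
where $\sigma$ is any chamber with $w\in V(p,\sigma)$. For a simplex
$\tau\subset\geo X$ of type $\taumod$ we put $a(p,\tau)=+\infty$ and
$\mu_t(p,\tau)=[p,\sigma,t\varpi]$, where $\sigma\supset\tau$.
\end{dfn}

The choice of $\sigma$ does not matter. In a symmetric space, $p$ and $w$
determine the face of $\sigma$ of type $\taumod$. In a building, use
(\ref{eq:dom}) and Fact~\ref{fact:buil}(i). For a parametrized flat $\phi$ and
$v\in C(\tau)$ with $a(v)>t$ we have $\mu_t(\phi(0),\phi(v))=\phi(t\varpi_\tau)$.

\begin{lem}[Contraction]\label{lem:contr}
There is $\kappa=\kappa(X)>0$ such that, whenever $a(p,w)>t+d(w,w')$,
$$d(\mu_t(p,w),\mu_t(p,w'))\le d(w,w')\cdot e^{-\kappa(a(p,w)-t-d(w,w'))}.$$
\end{lem}

\begin{proof}
On the segment $ww'$ we have $a(p,\cdot)\ge a(p,w)-d(w,w')>t$.

Suppose that $X$ is a building, and let $F\supset ww'$ be an apartment. For
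$z\in F-\{p\}$, the direction of $zp$ has an antipode tangent to $F$. So $pz$
extends to a ray which continues inside $F$. Therefore $F$ is covered by the
finitely many closed sets $V(p,\sigma)$ with $\sigma\subset\geo F$. The marker is
constant on the intersection of $ww'$ with each of them, and hence on $ww'$.

Suppose that $X$ is a symmetric space, and let $K<G$ be the stabilizer of $p$.
In the polar coordinates $k\exp(v)p$ on the regular set, the metric is
$$|dv|^2+\sum_{\beta}\sinh^2\beta(v)\,|Y_\beta|^2 .$$
Here $\beta$ runs over the positive restricted roots (not normalized), and the
$Y_\beta$ are the root components of $k^{-1}dk$. The marker map is
$k\exp(v)p\mapsto k\exp(t\varpi)p$. Its differential therefore has norm at most
$\max_\beta\sinh(t\beta(\varpi))/\sinh\beta(v)$. By (\ref{eq:dom}) we have
$\beta(v)\ge a(v)\beta(\varpi)$. Since $\sinh s/\sinh s'\le e^{s-s'}$ for
$0<s\le s'$, the norm is at most $e^{-\kappa(a(v)-t)}$ where $a(v)>t$. Here
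$\kappa$ is the least positive value of $\beta(\varpi)$, over all roots and face
types.

The marker map is continuous on $\{a(p,\cdot)>t\}$, because $K$ is compact. The
singular points form a finite union of submanifolds of codimension $\ge2$. We
can thus integrate the bound along paths in the regular set which converge to
$ww'$ in $C^1$.
\end{proof}

\begin{lem}[Change of base point]\label{lem:base}
If $\eta$ is a tip with $a(p,\eta)>t+d(p,p')$, then
$$d(\mu_t(p,\eta),\mu_t(p',\eta))\le2\,d(p,p').$$
\end{lem}

\begin{proof}
For a simplex, use (\ref{eq:asy}). If $\eta=[p,\sigma,v]$, put
$\eta'=[p',\sigma,v]$. By (\ref{eq:asy}), both $d(\eta,\eta')$ and
$d(\mu_t(p,\eta),\mu_t(p',\eta'))$ are at most $d(p,p')$. Since
$a(p',\eta')=a(p,\eta)$, Lemma~\ref{lem:contr} gives the same bound for
$d(\mu_t(p',\eta'),\mu_t(p',\eta))$.
\end{proof}

\subsection{Almost opposite markers}

\begin{lem}\label{lem:opp}
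There is $\eps=\eps(X)>0$ with the following property. Let $\phi$ be a
parametrized flat, $z=\phi(0)$, let $\tau\subset\geo\Fmod$ have type $\taumod$,
and let $t\ge1/\eps$. Suppose that the tips $\eta_\pm$ satisfy
$$a^\pm(z,\eta_\pm)>t+1\quad\hbox{ and }\quad
d(\mu^\pm_t(z,\eta_\pm),\phi(\pm t\varpi_\tau))\le\eps t .$$
Then $\diamot(\eta_-,\eta_+)$ meets the ball $\bar B(z,1)$.
\end{lem}

\begin{proof}
For $w\in\bar B(z,1)$, let $\tau_\pm(w)$ be $\eta_\pm$ if this is a simplex.
Otherwise, let it be a simplex of type $\taumod^\pm$ with
$\eta_\pm\in V(w,\ost(\tau_\pm(w)))$. In both cases
$\mu_t^\pm(w,\eta_\pm)=\mu_t^\pm(w,\tau_\pm(w))$. By Fact~\ref{fact:diamo}, it
suffices to find $w$ such that the $\tau_\pm(w)$ are opposite and
$w\in P(\tau_-(w),\tau_+(w))$.

Let $X$ be a building. The segments from $z$ to $\mu_t^\pm(z,\eta_\pm)$ and to
$\phi(\pm t\varpi_\tau)$ have the same type and the same length $\ge t$. By
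comparison, their angle is at most $2\arcsin(\eps/2)$. It is also one of the
finitely many angles between $W$-translates of $\varpi$, so it vanishes if $\eps$
is small. The two rays $s\mapsto\mu_s^\pm(z,\tau_\pm(z))$ then form a line, and
$w=z$ works.

Let $X$ be a symmetric space. By homogeneity we may fix $\phi$, and we identify
$\pm\tau$ with their images in $\geo X$. The pairs of opposite simplices form an
open $G$-orbit in the product of the two flag manifolds. Hence there is a
continuous map $\gamma$ from a neighborhood of $(-\tau,\tau)$ to $G$ with
$$\gamma(\tau_-,\tau_+)\cdot(-\tau,\tau)=(\tau_-,\tau_+)
\quad\hbox{ and }\quad d(\gamma(\tau_-,\tau_+)z,z)\le1 .$$
The simplices $\tau_\pm(w)$ are unique and depend continuously on $w$. By
(\ref{eq:asy}) and Lemma~\ref{lem:base},
$$d(\mu_t^\pm(z,\tau_\pm(w)),\phi(\pm t\varpi_\tau))\le3+\eps t\le4\eps t .$$
Angle comparison at $z$ shows that $(\tau_-(w),\tau_+(w))$ lies in the domain of
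$\gamma$ if $\eps$ is small. The self-map
$w\mapsto\gamma(\tau_-(w),\tau_+(w))z$ of $\bar B(z,1)$ has a fixed point by
Brouwer's theorem. Since $z\in P(-\tau,\tau)$, this fixed point has the required
property.
\end{proof}

\section{Regular flats and regular maps}\label{sec:maps}

\subsection{Essential simplices}

We call a linear map $\ell:\R^m\to\Fmod$ {\em regular} if $b\circ\ell>0$ on the
unit sphere $S^{m-1}$. For a simplex $\xi\subset\geo\Fmod$ we put
$U_\xi=S^{m-1}\cap\ell^{-1}(C(\xi))$. Let
$$g=(a_1-a_k,\dots,a_{k-1}-a_k):\Fmod\to\R^{k-1}.$$
If $\tau$ has type $\taumod$, then $a\circ\ell=0<b\circ\ell$ on
$\partial U_\tau$, so $g\circ\ell$ has no zero there.

\begin{dfn}[Essential simplex]
Let $\ell:\R^k\to\Fmod$ be regular. A simplex $\tau\subset\geo\Fmod$ of type
$\taumod$ is {\em essential} for $\ell$ if $\deg(g\circ\ell,U_\tau,0)\ne0$. For
$k=1$ we take this to mean $U_\tau\ne\emptyset$.
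\end{dfn}

We have $g^-(\ell u)=g(\ell(-u))$ and $U_{-\tau}=-U_\tau$. Hence, if $\tau$ is
essential with respect to $\T$, then $-\tau$ is essential with respect to
$\iota\T$.

\begin{lem}\label{lem:ess}
Let $\ell:\R^m\to\Fmod$ be regular. Then $m\le k$. If $m=k$, then essential
simplices exist, and $S^{k-1}$ is covered by the sets $U_\xi$, where $\xi$ runs
over the faces of types $\taumod^1,\dots,\taumod^k$ of the essential simplices.
\end{lem}

\begin{proof}
Consider the sets $U_\xi$, indexed by the pairs $(i,\xi)$ with $\xi$ of type
$\taumod^i$. They cover $S^{m-1}$, because $\ell$ is regular. Each nonempty
intersection is the trace of an open convex cone not containing $0$, and so it
is contractible. Two sets with the same index $i$ are disjoint. The nerve
$\mathcal N$ therefore has dimension $\le k-1$, and its $(k-1)$-simplices
correspond to the simplices $\tau$ of type $\taumod$ with $U_\tau\ne\emptyset$.

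To the pair $(i,\xi)$ we attach the function which equals
$a_i\circ\ell/\sum_ja_j\circ\ell$ on $U_\xi$ and vanishes elsewhere. This is a
continuous partition of unity. By the nerve theorem, it defines a homotopy
equivalence $\Phi:S^{m-1}\to\mathcal N$. It follows that $m\le k$.

The remaining assertions are obvious for $m=k=1$, so let $m=k\ge2$. The class
$\Phi_*[S^{k-1}]$ is a nonzero simplicial $(k-1)$-cycle. Its coefficient on the
simplex corresponding to $\tau$ is the local degree of $\Phi$ over the
barycenter. The preimage of this open simplex is $U_\tau$. In suitable affine
coordinates centered at the barycenter, $\Phi$ is given there by
$g\circ\ell/\sum_ja_j\circ\ell$. The coefficient is thus
$\pm\deg(g\circ\ell,U_\tau,0)$, and the cycle is supported precisely on the
essential simplices. In particular, these exist.

Let $U$ be the union of the sets $U_\xi$ belonging to vertices of the support.
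The nerve of this subfamily has dimension $k-1$ and contains the cycle. So
$H_{k-1}(U)\ne0$, again by the nerve theorem. A proper open subset of $S^{k-1}$
has no homology in degree $k-1$. Hence $U=S^{k-1}$.
\end{proof}

\begin{cor}\label{cor:proj}
Let $\ell:\R^k\to\Fmod$ be regular, and let $W'<W$ fix all essential simplices.
If $\pi$ is the orthogonal projection onto the fixed space of $W'$, then
$\pi\circ\ell$ is regular.
\end{cor}

\begin{proof}
Let $u\in S^{k-1}$. Then $\ell u\in C(\xi)$ for a face $\xi$, of some type
$\taumod^i$, of an essential simplex. The cone $C(\xi)$ is convex and
$W'$-invariant, and $\pi$ is the average over $W'$. So $\pi\ell u\in C(\xi)$, and
$a_i(\pi\ell u)>0$.
\end{proof}

\subsection{Chains and limit simplices}

In this section, $\Om\subset\R^k$ is closed and $q:\Om\to X$ is
$(\T,L,A)$-regular. We put
$$\delta=\frac1{48L^2}.$$
Given a base point $x\in\Om$ with image $p=q(x)$, we call $y\in\Om$ {\em good} if
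$a(p,q(y))\ge|y-x|/2L$.

Let $y$ be good with $s=|y-x|>16LA$, and let $y'\in\Om$ satisfy
$|y'-y|\le3\delta s$. Then $d(q(y),q(y'))\le3L\delta s+A\le s/8L$.
Lemma~\ref{lem:contr} gives
\begin{equation}\label{eq:step}
d\bigl(\mu_t(p,q(y)),\mu_t(p,q(y'))\bigr)\le s\,e^{-\kappa s/4L}
\qquad\hbox{for }t\le s/8L .
\end{equation}

\begin{dfn}[Chain]
A {\em chain} based at $x$ is a sequence of good points $y_0,y_1,\dots$ with
$|y_{j+1}-y_j|\le\delta|y_j-x|$ which is finite or tends to infinity. It is
{\em reduced} if $|y_j-y_i|>\delta|y_i-x|$ whenever $j\ge i+2$.
\end{dfn}

By omitting points, any finite chain can be made reduced without changing its
endpoints. Any two points of a connected set of good points at positive distance
from $x$ are joined by a chain inside that set.

\begin{lem}[Markers along chains]\label{lem:chain}
There is $R_0=R_0(L,X)\ge1$ such that the following holds for
$R>\max(R_0,16LA)$ and $t\le R/8L$. If a chain does not enter the open ball
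$B(x,R)$, then the markers $\mu_t(p,q(y_j))$ have mutual distances $\le1/R$.
\end{lem}

\begin{proof}
It suffices to treat the endpoints of a finite reduced chain. In the shell
$2^nR\le|y-x|\le2^{n+1}R$, the points with even index are
$2^n\delta R$-separated, and so are those with odd index. The shell thus contains
at most $n_0=2(1+4/\delta)^k$ points of the chain. By (\ref{eq:step}), the
distance in question is at most
$$n_0\sum_{n\ge0}2^{n+1}R\,e^{-2^n\kappa R/4L},$$
which is $\le1/R$ for large $R$.
\end{proof}

Consider an infinite chain. Applied to its tails, the lemma shows that
$\mu_t(p,q(y_j))$ converges as $j\to\infty$, for every $t$. The limit points form
a geodesic ray, and they have $\De$-distance $t\varpi$ from $p$. So they are the
markers $\mu_t(p,\tau)$ of a unique simplex $\tau\subset\geo X$ of type
$\taumod$, which we call the {\em limit} of the chain. Under the hypotheses of
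the lemma,
\begin{equation}\label{eq:lim}
d(\mu_t(p,q(y_0)),\mu_t(p,\tau))\le1/R .
\end{equation}

\begin{dfn}[Limit simplices]
Let $\La_+(q)$ be the set of limits of all infinite chains, with all base points
$x\in\Om$. Let $\La_-(q)$ be the corresponding set for $\iota\T$.
\end{dfn}

\begin{prop}[Finiteness]\label{prop:finite}
Each of the sets $\La_\pm(q)$ has at most $2k(10L)^{2k-2}$ elements. They are
empty if $\Om$ is compact.
\end{prop}

\begin{proof}
The second assertion is clear. Let $\tau_1,\dots,\tau_n\in\La_+(q)$ be distinct,
and choose chains with these limits. Let $x_j$ be their base points and
$p_j=q(x_j)$. Take $R$ large and $t=R/8L$. On the $j$-th chain, let
$y^j=x_j+s_ju_j$, with $|u_j|=1$, be the successor of the last point in
$B(x_j,R)$. Then $R\le s_j\le(1+\delta)R$, and (\ref{eq:lim}) gives
$$d(\mu_t(p_j,q(y^j)),\mu_t(p_j,\tau_j))\le1 .$$
Suppose that $|u_i-u_j|\le\delta$ for some $i\ne j$. For large $R$ we then have
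$$|y^i-y^j|\le|x_i-x_j|+\delta R+\delta(1+\delta)R\le3\delta s_i .$$
By (\ref{eq:step}), $\mu_t(p_i,q(y^i))$ is within distance $1$ of
$\mu_t(p_i,q(y^j))$. By Lemma~\ref{lem:base}, the latter point is within distance
$2d(p_i,p_j)$ of $\mu_t(p_j,q(y^j))$. Altogether,
$$d(\mu_t(p_i,\tau_i),\mu_t(p_j,\tau_j))\le3+2d(p_i,p_j).$$
This is impossible for large $R$, because the two rays are not asymptotic.

So the $u_j$ are $\delta$-separated if $R$ is large. The balls of radius
$\delta/2$ around them are disjoint and lie in the shell with radii
$1\pm\delta/2$. Comparing volumes, we get
$n\le2k(1+2/\delta)^{k-1}\le2k(10L)^{2k-2}$.
\end{proof}

\subsection{Almost flat balls}

We use the following theorem of Kirchheim \cite[Theorem 2]{Ki}. If $f$ is a
Lipschitz map from a euclidean ball to a metric space, then for almost every
point $c$ there is a seminorm with
$d(f(u),f(u'))=\|u-u'\|+o(|u-c|+|u'-c|)$.

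\begin{lem}[Differentiation]\label{lem:diff}
Let $q_n$ be $(\T,L,A_n)$-regular maps defined on the balls
$\bar B(0,R_n)\subset\R^m$, where $R_n/(A_n+1)\to\infty$. After passing to a
subsequence, there are points $x_n$ with $|x_n|\le R_n/2$, radii $\rho_n$ with
$$\rho_n/R_n\to0\quad\hbox{ and }\quad\rho_n/(A_n+1)\to\infty,$$
parametrized flats $\phi_n$, and a linear map $\ell:\R^m\to\Fmod$, such that
\begin{equation}\label{eq:flat}
\sup_{|u|\le1}d\bigl(q_n(x_n+\rho_nu),\phi_n(\rho_n\ell u)\bigr)=o(\rho_n).
\end{equation}
Any linear map $\ell$ satisfying (\ref{eq:flat}) is regular.
\end{lem}

\begin{proof}
Consider the functions $d_n(u,u')=R_n^{-1}d(q_n(R_nu),q_n(R_nu'))$ on pairs of
points of the unit ball. They are $L$-Lipschitz in each variable, up to additive
errors tending to $0$. A subsequence converges uniformly to a metric $d_\infty$,
which is $L$-bilipschitz to the euclidean one. We apply Kirchheim's theorem to
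the identity map into this metric, at a point $c$ with $|c|<1/2$. The resulting
seminorm is a norm.

Let $r_n\to0$ so slowly that $\sup|d_n-d_\infty|=o(r_n)$ and
$r_nR_n/(A_n+1)\to\infty$. Put $x_n=R_nc$ and $\rho_n=r_nR_n$. The maps
$u\mapsto q_n(x_n+\rho_nu)$ then induce an isometric embedding
$$q_\omega:(\R^m,\|\cdot\|)\to X_\omega
=\omega\hbox{-}\!\lim(\rho_n^{-1}X,q_n(x_n)),$$
where $\omega$ is a nonprincipal ultrafilter. Geodesics in $X_\omega$ are unique,
so the image is convex. It is therefore CAT(0), and the norm is euclidean. By
Fact~\ref{fact:buil}, the image lies in an apartment.

In this apartment we choose two points whose Weyl hull contains
$q_\omega(\bar B(0,1))$. Let $F_n\subset X$ be maximal flats through
representatives of the two points. Their ultralimit is an apartment through these
points, so it contains $q_\omega(\bar B(0,1))$. Parametrize $F_n$ by $\phi_n$ so
that $\phi_n(0)$ is the point nearest to $q_n(x_n)$, and put
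$\phi_\omega(v)=(\phi_n(\rho_nv))_n$. On the unit ball, the map
$\phi_\omega^{-1}\circ q_\omega$ is affine and fixes $0$. It thus extends to a
linear map $\ell$. For each $u$, the distance in (\ref{eq:flat}), divided by
$\rho_n$, has ultralimit $0$. Using finite nets in the ball and the coarse
Lipschitz bound, we obtain (\ref{eq:flat}) along a subsequence.

Finally, (\ref{eq:flat}) and $A_n=o(\rho_n)$ imply $b(\ell u)\ge|u|/L$.
\end{proof}

\section{The Morse Lemma for regular quasiflats}\label{sec:morse}

\subsection{Continuation of essential simplices}

The following proposition carries information from an almost flat ball out to
the boundary of the domain, however far away that is.

\begin{prop}[Continuation]\label{prop:cont}
Let $q_n:\Om_n\to X$ be $(\T,L,A_n)$-regular, where $\Om_n\subset\R^k$ is closed
and contains $\bar B(0,R_n)$. Let $x_n,\rho_n,\phi_n,\ell$ satisfy the conclusion
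of Lemma~\ref{lem:diff}, and put $z_n=\phi_n(0)$ and $t_n=\rho_n/8L$. If $\tau$
is essential for $\ell$, then for large $n$ there are tips
$\eta_n\in q_n(\partial\Om_n)\cup\La_+(q_n)$ with
$$a(z_n,\eta_n)\ge3t_n\quad\hbox{ and }\quad
d\bigl(\mu_{t_n}(z_n,\eta_n),\phi_n(t_n\varpi_\tau)\bigr)=o(t_n).$$
\end{prop}

\begin{proof}
We take $n$ large and drop it from the notation. We translate the domain so that
$x=0$, and we put $p=q(0)$. Then $d(p,z)=o(t)$.

{\em Step 1: A closed set of good points.}
Since $q$ need not be continuous, we introduce the continuous functions
$$h_i(y)=\inf_{y'\in\Om}\bigl(a_i(p,q(y'))+L|y-y'|\bigr)$$
on $\R^k$. On $\Om$ they satisfy $a_i(p,q(\cdot))-A\le h_i\le a_i(p,q(\cdot))$.
Let
$$h=(h_1-h_k,\dots,h_{k-1}-h_k),\qquad Z=\{y\in\R^k:|y|\ge\rho,\ h(y)=0\}.$$
Every $y\in Z\cap\Om$ is good, because
\begin{equation}\label{eq:good}
a(p,q(y))\ge\min_ih_i(y)=\max_ih_i(y)\ge\frac{|y|}L-2A\ge\frac{|y|}{2L}\ge4t .
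\end{equation}

{\em Step 2: The inner sphere.}
If $|u|=1$ and $\rho u\in Z$, then $a(\rho\ell u)\ge3t$ by (\ref{eq:flat}) and
(\ref{eq:good}). So $Z\cap\rho S^{k-1}$ is the disjoint union of the relatively
open, hence compact, sets $K_{\tau'}=Z\cap\rho U_{\tau'}$, where $\tau'$ has type
$\taumod$. Lemmas~\ref{lem:contr} and~\ref{lem:base} give
\begin{equation}\label{eq:inner}
d(\mu_t(p,q(y)),\phi(t\varpi_{\tau'}))=o(t)
\quad\hbox{ uniformly for }y\in K_{\tau'} .
\end{equation}
The mutual distances of the points $\phi(t\varpi_{\tau'})$ are fixed positive
multiples of $t$. By Lemma~\ref{lem:chain}, no connected subset of $Z\cap\Om$
meets two different sets $K_{\tau'}$.

{\em Step 3: For every $R>\rho$, some connected subset of $Z\cap\Om$ meets both
$K_\tau$ and $\partial\Om\cup RS^{k-1}$.}
For $k=1$ this is clear, since $Z=\{|y|\ge\rho\}$. Let $k\ge2$ and suppose that
it fails. We apply Fact~\ref{fact:top}(ii) to $Z\cap\Om\cap\bar B(0,R)$. In view
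of Step 2, we obtain an open and closed subset $K'\supset K_\tau$ which misses
$\partial\Om$, the sphere $RS^{k-1}$, and all $K_{\tau'}$ with $\tau'\ne\tau$.
Then $K'$ is compact and open in $Z$. So it has a bounded open neighborhood $O$
in $\{|y|\ge\rho\}\cong S^{k-1}\times[\rho,\infty)$ with $\bar O\cap Z=K'$. The
zeros of $h$ in the innermost slice of $O$ form the set $K_\tau$. Excision and
Fact~\ref{fact:top}(iii) yield
$$\deg(h(\rho\,\cdot),U_\tau,0)=\deg(h(\rho\,\cdot),O_\rho,0)=0 .$$
On the other hand, (\ref{eq:flat}) shows that the maps $\rho^{-1}h(\rho\,\cdot)$
converge to $g\circ\ell$ uniformly on $S^{k-1}$. For large $n$, independently of
$R$, the left-hand side therefore equals $\deg(g\circ\ell,U_\tau,0)\ne0$. This is
a contradiction.

{\em Step 4: The tip.}
If one of these connected sets contains a point $y\in\partial\Om$, we put
$\eta=q(y)$. Otherwise, there are finite reduced chains in $Z\cap\Om$ which start
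in $K_\tau$ and end arbitrarily far out. The $j$-th point of such a chain has
norm at most $(1+\delta)^j\rho$. A diagonal argument gives an infinite sequence
$(y_j)$ in the closed set $Z\cap\Om$ with $y_0\in K_\tau$ and
$|y_{j+1}-y_j|\le\delta|y_j|$, such that $|y_j-y_i|\ge\delta\rho$ for $j\ge i+2$.
It tends to infinity, so it is a chain. We let $\eta\in\La_+(q)$ be its limit.

In both cases $a(p,\eta)\ge4t$. By Lemma~\ref{lem:chain} or (\ref{eq:lim}), the
marker $\mu_t(p,\eta)$ is within distance $1$ of $\mu_t(p,q(y_0))$ for some
$y_0\in K_\tau$. We conclude by (\ref{eq:inner}), moving the base point from $p$
to $z$ with Lemma~\ref{lem:base}.
\end{proof}

\subsection{Quasiflats in model spaces}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (i) and (ii) are special cases of (iii). We prove (iii) with
$\La_\pm=\La_\pm(q)$. These sets have the required size by
Proposition~\ref{prop:finite}. Let $\mathcal D(q)$ be the union of
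$q(\partial\Om)$ and of all diamonds with tips
$\eta_\pm\in q(\partial\Om)\cup\La_\pm(q)$.

Suppose that no constant $C(L,X)$ works. There are only finitely many tuples
$\T$. After translating the domains, we thus find $(\T,L,A_n)$-regular maps
$q_n:\Om_n\to X$ with $0\in\Om_n$ and
$$d(q_n(0),\mathcal D(q_n))>LR_n+A_n,\qquad\hbox{where }R_n=n(A_n+1).$$
Then $\bar B(0,R_n)$ misses $\partial\Om_n$, and so it lies in $\Om_n$. We apply
Lemma~\ref{lem:diff}. The points $z_n=\phi_n(0)$ satisfy
\begin{equation}\label{eq:near}
d(q_n(0),z_n)\le LR_n/2+o(R_n).
\end{equation}
By Lemma~\ref{lem:ess}, the regular linear map $\ell$ has an essential simplex
$\tau$. Its antipode $-\tau$ is essential with respect to $\iota\T$. We apply
Proposition~\ref{prop:cont} to both and obtain tips
$\eta_n^\pm\in q_n(\partial\Om_n)\cup\La_\pm(q_n)$. Since $t_n\to\infty$, they
satisfy the hypotheses of Lemma~\ref{lem:opp} for large $n$. Hence
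$d(z_n,\mathcal D(q_n))\le1$. Together with (\ref{eq:near}), this contradicts the
choice of $q_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Partition the vertices of $\simod$ into $k$ nonempty sets, and let $\taumod^i$ be
the faces which they span. Then $\taumod=\simod$. At each point of $\Theta$ fewer
than $k$ simple roots vanish, so one of the $a_i$ is positive. By compactness,
$b$ has a positive lower bound on $\Theta$. Thus $q$ is $\T$-regular with
controlled constants. Parallel sets of type $\simod$ are maximal flats, and
Theorem~\ref{thm:main} gives the result.
\end{proof}

\begin{rem}[Quasigeodesics]\label{rem:kone}
For $k=1$ and an interval $\Om$, regularity is required in \cite{KLP} only for
the chords $q(x)q(y)$ with $x<y$. This matters when $\iota\taumod\ne\taumod$.
Our proof covers this case as well. One then has $\ell(1)\in C(\tau)$ for some
$\tau$ of type $\taumod$. In Proposition~\ref{prop:cont} one takes
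$Z=[\rho,\infty)$ for $\tau$, and $Z=(-\infty,-\rho]$ for $-\tau$. So $\eta_+$
comes from the right end of $\Om$, and $\eta_-$ from the left end. By the proof of
Proposition~\ref{prop:finite}, chains tending to the same end have the same
limit. Hence $q$ is close to a single diamond, Weyl cone or parallel set.
\end{rem}

\subsection{Optimal parallel sets in symmetric spaces}

So far we used only one essential simplex. We now use all of them. Let $X$ be a
symmetric space. Fix a parametrized flat $\phi$ and put $z=\phi(0)$. We identify
$\Fmod$ with the subspace of the Lie algebra $\mathfrak g$ of $G$ which generates
the transvections along this flat. For $0\ne v\in\Fmod$, let $P(v)$ be the
parallel set of the line $\phi(\R v)$. It is preserved by the centralizer of $v$.
It is also the parallel set of $\phi(F_v)$, where $F_v\subset\Fmod$ is the fixed
space of the stabilizer $W_v<W$.

The next lemma is a form of the usual slice at a semisimple element.

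\begin{lem}\label{lem:slice}
There are an $\Ad(G)$-invariant neighborhood $\mathcal U_v$ of $v$ in
$\mathfrak g$ and an equivariant map $H\mapsto P_v(H)$ from $\mathcal U_v$ to the
set of translates of $P(v)$, such that $d(z,P_v(H))\to0$ as $H\to v$.
\end{lem}

\begin{proof}
The operator $\ad v$ is diagonalizable. Let its eigenvalues be more than $2\eps$
apart, and put $\mathfrak l=\ker\ad v$. Let $\mathcal U_v$ consist of the elements
$$H=\Ad(\gamma)(v+Y),\qquad\gamma\in G,\quad Y\in\mathfrak l,\quad
\|\ad Y\|<\eps,$$
and put $P_v(H)=\gamma P(v)$.

Since $\ad Y$ commutes with $\ad v$, the $\lambda$-eigenspace of
$\ad(\Ad(\gamma)v)$ is the sum of the generalized eigenspaces of $\ad H$ for the
complex eigenvalues within distance $\eps$ of $\lambda$. So $H$ determines
$\Ad(\gamma)v$, and $P_v(H)$ is well defined. The map $(\gamma,Y)\mapsto H$ is a
submersion at $(e,0)$, because $\mathfrak g=[\mathfrak g,v]\oplus\mathfrak l$.
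Hence $\mathcal U_v$ is a neighborhood of $v$, and as $H\to v$ we can choose
$\gamma\to e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}(i)]
A pair of opposite simplices in $\geo X$ can be written as
$(\tau_-,\tau_+)=\gamma(-\tau,\tau)$ with $\tau\subset\geo\Fmod$. We put
$H(\tau_-,\tau_+)=\Ad(\gamma)\varpi_\tau$. The stabilizer of $(-\tau,\tau)$ is the
centralizer of $\varpi_\tau$, so this is well defined, continuous and
equivariant.

For each nonempty set $\cE$ of simplices of $\geo\Fmod$, fix a generic linear
combination $v_\cE=\sum_{\tau\in\cE}c^\cE_\tau\varpi_\tau$. Generic means that
$W_{v_\cE}$ fixes each $\varpi_\tau$, and hence each $\tau\in\cE$. We call $\cE$
{\em admissible} if $F_{v_\cE}$ contains a $k$-plane avoiding $\cS$. In that case
$P(v_\cE)$ lies in the parallel set of this $k$-plane.

Let $q:\R^k\to X$ avoid $\cS$. Each of the tuples $\T_J$ gives finite sets
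$\La^J_\pm(q)$. Let $\mathcal H(q)$ be the set of all $H(\tau_-,\tau_+)$, for
opposite simplices $\tau_\pm\in\La^J_\pm(q)$ and all $J$. Let $\mathcal P(q)$ be
the family of parallel sets
$$P_{v_\cE}\Bigl(\sum_{\tau\in\cE}c^\cE_\tau H_\tau\Bigr),$$
where $\cE$ is admissible, $H_\tau\in\mathcal H(q)$, and the sum lies in
$\mathcal U_{v_\cE}$. By Proposition~\ref{prop:finite}, the size of this family is
bounded in terms of $L$ and $X$. Moreover,
$\mathcal P(\gamma q)=\gamma\mathcal P(q)$ for $\gamma\in G$. It suffices to show
that $q$ stays within distance $C(L,X)(A+1)$ of the union of $\mathcal P(q)$.

If not, there are maps $q_n$ avoiding $\cS$, with constants $L$ and $A_n$, such
that $q_n(0)$ has distance $>LR_n$ from all members of $\mathcal P(q_n)$, where
$R_n=n(A_n+1)$. We apply Lemma~\ref{lem:diff}. After composing $q_n$ with
isometries, we may assume that $\phi_n=\phi$. The linear map $\ell$ is regular
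for every $\T_J$. Let $\cE$ be the set of simplices which are essential for
$\ell$ with respect to some $\T_J$, and let $v=v_\cE$. By
Corollary~\ref{cor:proj}, the projection of $\ell$ to $F_v$ is still regular for
every $\T_J$. Its image is a $k$-plane avoiding $\cS$, so $\cE$ is admissible.

Let $\tau\in\cE$ be essential with respect to $\T_J$. The domain has no boundary,
so Proposition~\ref{prop:cont} yields simplices $\tau_n^\pm\in\La^J_\pm(q_n)$. By
angle comparison at $z$, they converge to $\pm\tau$. They are therefore opposite
for large $n$, and $H_{\tau,n}=H(\tau_n^-,\tau_n^+)\to\varpi_\tau$. It follows
that $H_n=\sum c^\cE_\tau H_{\tau,n}\to v$. By Lemma~\ref{lem:slice}, the parallel
set $P_v(H_n)$ belongs to $\mathcal P(q_n)$ for large $n$, and its distance from
$z$ tends to $0$. This is a contradiction, since (\ref{eq:near}) holds as before.
\end{proof}

\section{Rank of the domain and examples}\label{sec:sharp}

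\subsection{Regular maps and asymptotic rank}

The {\em asymptotic rank} of a metric space $(M,d)$ is the supremum of all $m$
for which there are subsets $M_n\subset M$ and scales $r_n\to\infty$ such that
$(M_n,r_n^{-1}d)$ converges, in the Gromov--Hausdorff sense, to the unit ball of
an $m$-dimensional normed space; see \cite{KLa}.

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Such subsets give quasiisometric embeddings $\bar B(0,r_n)\to M$ of euclidean
$m$-balls, with a fixed multiplicative constant and additive constants $o(r_n)$.
We compose them with the regular map $M\to X$. Lemma~\ref{lem:diff} yields a
regular linear map on $\R^m$, and $m\le k$ by Lemma~\ref{lem:ess}.
\end{proof}

This also proves the first assertion of Theorem~\ref{thm:opt}(iii).

\subsection{Examples of regular quasiflats}

\begin{proof}[Proof of Theorem~\ref{thm:opt}(ii)]
Write $P=E\times Y$, where $E\cong\R^k$ is the given flat. If $Y$ is a point, take
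$E$ itself. Otherwise, choose unit speed rays $\gamma_0,\gamma_1,\dots$ in $Y$
from a common point, whose endpoints accumulate at every point of $\geo Y$. Put
$$f(x)=\gamma_j\bigl(\eps\min(|x|-4^j,\,4^{j+1}-|x|)\bigr)
\qquad\hbox{for }4^j\le|x|\le4^{j+1},$$
and $f=\gamma_0(0)$ on the unit ball. This map is $\eps$-Lipschitz. The
$\De$-length of the chord of its graph over $x,y\in E$ is within $\eps|x-y|$ of
$d_\De(x,y)$. So the graph avoids $\cS$ if $\eps$ is small. Its limit set contains
all points of $\geo P$ at angle $<\arctan(\eps/2)$ from $\geo E$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:opt}(iii)]
Let $1\le m<k$. Choose a generic subspace $E\subset\Fmod$ of dimension $m+1$
containing a unit vector $u$ in the interior of $\De$. It meets each singular
subspace of codimension $\ge m+1$ only in $0$. Hence there is $0<c\le1$ with
$$\max_{\alpha\in J}\alpha(v^+)\ge c|v|$$
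for all $v\in E$ and all sets $J$ of $k$ simple roots. Fix $T$ with
$e^{-T}\le c/2$, and identify $\R^m$ with a hyperplane of $E$ containing $u$.

Choose an infinite gallery $\sigma_0,\sigma_1,\dots$ in $\geo X$ which accumulates
at every chamber. Fix $z\in X$, and let $\phi_j$ be the parametrized flat which
maps $\De$ onto $V(z,\sigma_j)$. Then $\phi_{j-1}$ and $\phi_j$ agree on a wall
$M_j\subset\Fmod$. There is a Lipschitz path $Q:\R\to SO(E)$, constant on
$(-\infty,0]$, such that for all $j\ge1$
$$Q(s)\R^m\subset M_j\ \hbox{ if }|s-4jT|\le T,\qquad Q((4j+2)T)=\mathrm{id}.$$
The self-map $f(x)=Q(\log|x|)x$ of $E$ is Lipschitz and preserves norms. Its
inverse has the same form, so $f$ is bilipschitz. For $x\in\R^m$ put
$$q(x)=\phi_j(f(x))\qquad\hbox{if }4jT\le\log|x|\le4(j+1)T,$$
and use $\phi_0$ also on the unit ball.

Let $|x|\le|y|$. If $|y|\le e^T|x|$, then the choice of $Q$ ensures that
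$q=\phi_j\circ f$ at both points for one and the same $j$. So
$d_\De(q(x),q(y))=(f(y)-f(x))^+$. If $|y|>e^T|x|$, then $d_\De(q(x),q(y))$ is
within $|x|\le c|y|/2$ of $f(y)^+$. The same holds, with the opposite vectors, for
the reversed chords. Thus $q$ avoids $\cS$.

The points $q(e^{(4j+2)T}u)=[z,\sigma_j,e^{(4j+2)T}u]$ accumulate at all ideal
points of type $u$. These form a connected real analytic manifold on which $G$
acts faithfully. The ideal boundary of the parallel set of a line is fixed by the
transvections along the line, so it meets this manifold in a nowhere dense set.
Finitely many such boundaries therefore cannot contain the limit set of $q$.
\end{proof}

\begin{exa}[The number of limit simplices]\label{ex:number}
Let $Y$ be the tree made of infinitely many rays with a common origin. Let
$X=Y^k$, and let $a_i$ be the distance in the $i$-th factor. Subdivide the
boundary of $[-1,1]^k$ into cubes of side $2/n$, and pass to the barycentric
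subdivision. Give a vertex the color $i$ if it is the center of a cube of
dimension $i-1$. Each $x\in\R^k$ is uniquely a sum $\sum_v\lambda_v(x)v$ with
coefficients $\lambda_v(x)\ge0$ supported on the vertices of one simplex. Assign
to each vertex $v$ a ray of its own in the factor given by its color, and let
$q(x)\in X$ have coordinate $n^{-1/2}\lambda_v(x)$ on this ray. Then
$$\sum_ia_i(q(x),q(y))=n^{-1/2}\sum_v|\lambda_v(x)-\lambda_v(y)| .$$
The sum over $v$ lies between $k^{-1/2}|x-y|$ and $C(k)\,n|x-y|$. So $q$ is
$(\T,L,0)$-regular with $L=O(\sqrt n)$.

Suppose that $\La_\pm$ satisfy the conclusion of Theorem~\ref{thm:main}(iii). The
endpoint of each ray used is a limit point of $q$, and hence a vertex of an
apartment spanned by two chambers $\sigma_\pm\in\La_\pm$. In a product of trees,
it is then a vertex of $\sigma_-$ or of $\sigma_+$. There are at least $n^{k-1}$
such rays. Hence $|\La_-|+|\La_+|\ge n^{k-1}/k\ge c(k)L^{2k-2}$ with $c(k)>0$.
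\end{exa}

\begin{thebibliography}{EFW}

\bibitem[BPS]{BPS} J.~Bochi, R.~Potrie, A.~Sambarino,
{\em Anosov representations and dominated splittings},
J. Eur. Math. Soc. 21 (2019), 3343--3414.

\bibitem[EF]{EF} A.~Eskin, B.~Farb,
{\em Quasi-flats and rigidity in higher rank symmetric spaces},
J. Amer. Math. Soc. 10 (1997), 653--692.

\bibitem[EFW]{EFW} A.~Eskin, D.~Fisher, K.~Whyte,
{\em Coarse differentiation of quasi-isometries I},
Ann. of Math. 176 (2012), 221--260.

\bibitem[Ha]{Ha} A.~Hatcher, {\em Algebraic Topology},
Cambridge University Press, 2002.

\bibitem[HKS]{HKS} J.~Huang, B.~Kleiner, S.~Stadler,
{\em Morse quasiflats I}, arXiv:1911.04656.

\bibitem[KLP]{KLP} M.~Kapovich, B.~Leeb, J.~Porti,
{\em A Morse Lemma for quasigeodesics in symmetric spaces and euclidean
buildings}, Geom. Topol. 22 (2018), 3827--3923. Numbers refer to the version of
July 2015, arXiv:1411.4176.

\bibitem[Ki]{Ki} B.~Kirchheim,
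{\em Rectifiable metric spaces: local structure and regularity of the Hausdorff
measure}, Proc. Amer. Math. Soc. 121 (1994), 113--123.

\bibitem[KLa]{KLa} B.~Kleiner, U.~Lang, {\em Higher rank hyperbolicity},
Invent. Math. 221 (2020), 597--664.

\bibitem[KL]{KL} B.~Kleiner, B.~Leeb,
{\em Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings},
Publ. Math. IHES 86 (1997), 115--197.

\bibitem[LS]{LS} U.~Lang, V.~Schroeder, {\em Quasiflats in Hadamard spaces},
Ann. Sci. \'Ecole Norm. Sup. 30 (1997), 339--352.

\bibitem[LeS]{LeS} J.~Leray, J.~Schauder,
{\em Topologie et \'equations fonctionnelles},
Ann. Sci. \'Ecole Norm. Sup. 51 (1934), 45--78.

\bibitem[Wh]{Wh} G.~T.~Whyburn, {\em Topological Analysis},
Princeton University Press, 1958.

\bibitem[Wo]{Wo} K.~Wortman, {\em Quasiflats with holes in reductive groups},
Algebr. Geom. Topol. 6 (2006), 91--117.

\end{thebibliography}

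\end{document}
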